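\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\I}{\mathcal I}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sg}{\mathfrak S}

\begin{document}
\title[De Polignac's conjecture and levels of distribution]{De Polignac's conjecture and the level of distribution of products of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N(x,d)$ count the gaps of length $d$ between consecutive primes up to $x$. We assume the generalized Riemann hypothesis and a quantitative Elliott--Halberstam conjecture for products of primes, with moduli up to $x^{1-(\log\log x)^{-15}}$. We prove that then $N(x,d)\ge x\exp(-(\log\log x)^5)$ for every even $d$ and all large $x$. More generally, any two admissible linear forms are simultaneously prime infinitely often. Under the same assumptions, every large even integer is a sum of two primes. No hypothesis on pairs of primes or on correlations of the M\"obius function is made. The proof combines an unconditional, very accurate form of Bombieri's asymptotic sieve with a multiplicative identity that relates different gaps.
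\end{abstract}
\maketitle

\section{Introduction}
Let $p_n$ be the $n$th prime, and let
\[
N(x,d)=\#\{p_n\le x:\ p_n-p_{n-1}=d\}.
\]
A value of $d$ that maximizes $N(x,d)$ is called a jumping champion. Erd\H os and Straus \cite{ES} showed that the champions tend to infinity, Goldston and Ledoan \cite{GL} that the large ones are primorials, and Wu and Feng \cite{WF} studied the most common patterns of $k+1$ consecutive primes. All of these papers assume a form of the Hardy--Littlewood conjecture. They therefore take for granted the most basic statement about $N(x,d)$, which de Polignac proposed in 1849.

\begin{conjecture}\label{pol}
For every even $d\ge2$ we have $N(x,d)\to\infty$.
\end{conjecture}

One would like to derive this from the distribution of primes in arithmetic progressions. Zhang \cite{Zh} proved in this way that $N(x,d)\to\infty$ for some $d$. Maynard \cite{Ma} obtained some $d\le12$ from the Elliott--Halberstam conjecture, and the Polymath project \cite{Po} obtained some $d\le6$ from its generalization to convolutions. It is argued in \cite{Po} that Selberg's parity obstruction prevents sieve methods from going further. Lau \cite{La} has deduced from the Elliott--Halberstam conjecture that the normalized gaps are dense in $[0,\infty)$, but this does not produce a prescribed gap. Murty and Vatwani \cite{MV} for twin primes, and Huang and Li \cite{HL} for Goldbach's problem, overcome the obstruction by also assuming that a correlation such as $\Lambda(n)\mu(n+h)$ is equidistributed in progressions.

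Recently OpenAI \cite{OA} proved the two-point Chowla conjecture, and L\"u, Wang and Wu \cite{LWW} proved that $\mu(p+2)$ has mean zero. Lichtman \cite{Li} and Hughes \cite{Hu} gave quantitative versions. Hughes still finds cancellation when $p+2$ is sifted up to $\exp((\log x)^{1/2-\epsilon})$, which is far short of what is needed to make it prime.

In this paper we deduce Conjecture \ref{pol} from two hypotheses on arithmetic progressions, neither of which involves a correlation. The first is the Riemann hypothesis for Dirichlet $L$-functions (GRH). The second is Conjecture \ref{EH} below, an estimate of Elliott--Halberstam type for products of primes.

Call two non-proportional forms $P_i(n)=a_in+b_i$, with integer coefficients and $a_1a_2\ne0$, an \emph{admissible pair} if no prime divides $P_1(n)P_2(n)$ for all $n$.

\begin{theorem}\label{T1}
Assume GRH and Conjecture \ref{EH}. Let $P_1,P_2$ be an admissible pair with $a_1,a_2>0$. For all sufficiently large $x$, there are at least $x\exp(-(\log\log x)^5)$ positive integers $n$ for which $P_1(n)$ and $P_2(n)$ are primes not exceeding $x$. In particular, for every even $d\ge2$ and all $x\ge x_0(d)$,
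\[
N(x,d)\ge x\exp\big(-(\log\log x)^5\big).
\]
\end{theorem}

This covers the twin primes and the Sophie Germain primes. The method also applies to sums.

\begin{theorem}\label{T2}
Assume GRH and Conjecture \ref{EH}. Every sufficiently large even integer $h$ has at least $h\exp(-(\log\log h)^5)$ representations as a sum of two primes.
\end{theorem}

Both theorems are conditional, and Conjecture \ref{EH} asks for more than the usual Elliott--Halberstam conjecture. We do not obtain the Hardy--Littlewood asymptotic formula, so the Jumping Champion Conjecture does not follow.

The proof has three steps. Let $\lambda$ be Liouville's function, and suppose that there are too few twin primes. First, an asymptotic sieve gives $\lambda(n(n+2))=-1$ whenever $n(n+2)$ has no small prime factor, with extremely few exceptions. Second, if $12\mid t$ and $N$ has many prime factors, then typically
\[
n'(n'+2)\cdot n''(n''+2)=N(N+t)\cdot(\text{a square})
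\]
for some such $n'$ and $n''$. The identity $(5\cdot7)(11\cdot13)=65\cdot77$ is an example. Hence $\lambda(N)=\lambda(N+t)$. Third, the asymptotic sieve turns this into twice the expected number of prime pairs with difference $t$, which GRH forbids on average over $t$. The second step uses the multiplicativity of $\lambda$ at large primes, and this is how the parity obstruction is avoided. The use of linear forms that share factors goes back to Heath-Brown \cite{HB}, Hildebrand \cite{Hi}, and Goldston, Graham, Pintz and Y\i ld\i r\i m \cite{GGPY}.

Throughout, $x$ is large,
\[
L=\log x,\qquad \ell=\log\log x,\qquad \I=(xL^{-7},x],
\]
and $\theta(n)$ equals $\log n$ for prime $n$ and $0$ otherwise. For an admissible pair we put $h=a_1b_2-a_2b_1$, and we order the forms so that $h>0$. The coefficients $a_1,a_2$ are fixed, and implied constants may depend on them. The coefficients $b_1,b_2$ may vary subject to $h\le x$.

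\section{The Elliott--Halberstam conjecture for products of primes}
Our main hypothesis is the following.

\begin{conjecture}\label{EH}
Let $k\ge0$, let $I_0,\dots,I_k\subset[x^{1/\ell^4},x]$ be intervals, and let $r(n)$ be the number of ways to write $n=q_0\cdots q_k$ with primes $q_i\in I_i$. Then, uniformly in $k$ and the intervals,
\[
\sum_{q\le x^{1-1/\ell^{15}}}\ \max_{v\le x}\ \max_{(a,q)=1}
\Big|\sum_{\substack{n\le v\\ n\equiv a\ (q)}}r(n)-\frac1{\varphi(q)}\sum_{n\le v}r(n)\Big|\ll xe^{-\ell^{15}}.
\]
\end{conjecture}

The usual conjecture has level $x^{1-\epsilon}$ and saving $L^{-A}$ for all fixed $\epsilon$ and $A$. Here $1/\epsilon$ and $A$ grow like powers of $\log\log x$. Square-root cancellation in each progression would give roughly $x^{1-1/(2\ell^{15})}$, which is much smaller than we require. The known irregularities in the distribution of primes \cite{FGHM} occur for moduli above $xe^{-\sqrt L}$, well beyond our range.

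We also need some standard results. The first is the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}. Suppose that events $E_p$, for primes $p\le z$, are such that $\bigcap_{p\mid d}E_p$ has measure $X\prod_{p\mid d}\gamma_p+r_d$ for squarefree $d$, where $0\le\gamma_p\le\min(C/p,1-1/C)$. Then for $s\ge1$ the set on which no $E_p$ occurs has measure
\begin{equation}\label{FL}
X\prod_{p\le z}(1-\gamma_p)\big(1+O_C(e^{-s})\big)+O\Big(\sum_{d\le z^s}|r_d|\Big).
\end{equation}
The upper and lower bounds come from sieve weights bounded by $1$ and supported on $d\le z^s$.

Put $w=e^{\sqrt L}$. Let $\Lambda^\sharp(n)=\prod_{p\le w}(1-1/p)^{-1}$ if $n$ has no prime factor up to $w$, and let $\Lambda^\sharp(n)=0$ otherwise. For intervals $I\subset[1,x]$, moduli $q\le x^{1-1/\ell^{15}}$, $(a,q)=1$ and even $0<t\le x$, the fundamental lemma gives
\begin{gather}
\sum_{n\in I,\ n\equiv a\ (q)}\Lambda^\sharp(n)=\frac{|I|}{\varphi(q)}+O\Big(\frac xqe^{-L^{1/3}}\Big),\label{S1}\\
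\sum_{n\in I}\Lambda^\sharp(n)\Lambda^\sharp(n+t)=\Sg(t)|I|+o(x),\label{S2}\\
\sum_{n\le x}\Big|\Lambda^\sharp(n)-\sum_{d\mid n,\ d\le\sqrt x}\rho_d\Big|\ll xe^{-L^{1/3}}\label{S3}
\end{gather}
for suitable $\rho_d\ll L$. Here
\[
\Sg(t)=\prod_{p\mid t}\frac p{p-1}\prod_{p\nmid t}\frac{p(p-2)}{(p-1)^2}\ge1
\]
is the singular series. For even $q$ we have $\Sg(qm)=\Sg(q)\prod_{p\mid m,\,p\nmid q}(1+\frac1{p-2})$. Expanding the product gives, uniformly in $q$,
\begin{equation}\label{SS}
\sum_{m\le M}\Sg(qm)=\frac q{\varphi(q)}\big(M+O(\log 2M)\big).
\end{equation}

GRH is used in two ways. It gives $\sum_{n\le v}\theta(n)\chi(n)=1_{\chi=\chi_0}v+O(x^{1/2}L^2)$ for $v\le x$ and characters modulo $q\le x$. Hence, for intervals $I\subset[1,x]$,
\begin{equation}\label{G1}
\sum_{\substack{a\bmod q\\(a,q)=1}}\Big(\sum_{n\in I,\ n\equiv a\ (q)}\theta(n)-\frac{|I|}{\varphi(q)}\Big)^2\ll xL^4.
\end{equation}
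It also gives the theorem of Selberg and Prachar \cite{Pr}: for fixed $q$, $(a,q)=1$ and $1\le H\le x$,
\begin{equation}\label{G2}
\int_{x/8}^{x}\Big(\sum_{v<n\le v+H,\ n\equiv a\ (q)}\Lambda(n)-\frac H{\varphi(q)}\Big)^2dv\ll HxL^2.
\end{equation}

\section{Lemmas}
Define parameters by
\[
\log y=\frac L{\ell^3},\qquad \Delta=\frac L{\ell^7},\qquad\sigma=\frac L{\ell^{10}},\qquad\log Y=\frac L{\ell^{14}}.
\]
An integer is \emph{rough} if it has no prime factor up to $y$. Let $K$ be the Gaussian density with mean $0$ and variance $\sigma^2$. For $\log y\le u\le L$ put
\[
\theta_u(n)=C_u\,\theta(n)K(\log n-u)\,1_{|\log n-u|\le\Delta},
\]
where $C_u$ is chosen so that $\sum_n\theta_u(n)/n=1$. The prime number theorem gives $C_u=1+O(e^{-\ell^6/3})$.

A \emph{weight of order} $k\ge0$ is a Dirichlet convolution
\[
f=\theta*\theta_{u_1}*\cdots*\theta_{u_k},\qquad u_i\ge\log y,\qquad \sum_iu_i\le L-\tfrac12\log y.
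\]
It is supported on products of $k+1$ primes. We have $k\le\ell^3$, and
\begin{equation}\label{sup}
0\le f(n)\le(k+1)!\,L^{k+1}\le e^{O(\ell^4)}\qquad(n\le x).
\end{equation}
If $n\in\I$ and $f(n)\ne0$, then all prime factors of $n$ exceed $y^{1/3}$, because $k\Delta=o(\log y)$.

A sequence $(c_n)$ is \emph{balanced} if it is supported on $\I$, satisfies $|c_n|\le e^{O(\ell^4)}$, and
\begin{equation}\label{bal}
\sum_{d\le x/Y}\max_v\Big|\sum_{n\le v,\ d\mid n}c_n\Big|\ll xe^{-\ell^{14}}.
\end{equation}

\begin{lemma}\label{AS}
If $(c_n)$ is balanced and $f$ is a weight of order $k$, then
\[
\sum_nc_nf(n)=(-1)^k\sum_nc_n\theta(n)+O(xe^{-\ell^5/2}).
\]
\end{lemma}

This is our asymptotic sieve. It is unconditional, and we prove it in the last section.

For an admissible pair and an interval $I$ with $P_1(I),P_2(I)\subset\I$, write
\[
C(f,g)=\sum_{n\in I}f(P_1(n))\,g(P_2(n)),\qquad M=C(\Lambda^\sharp,\Lambda^\sharp).
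\]

\begin{lemma}\label{corr}
Assume Conjecture \ref{EH}. If $f$ and $g$ are weights of orders $k$ and $k'$, then
\[
C(f,g)=M+(-1)^{k+k'}\big(C(\theta,\theta)-M\big)+O(xe^{-\ell^5/2}).
\]
\end{lemma}

\begin{proof}
Write $g^\flat=g-\Lambda^\sharp$, and similarly for the other weights. On $\I$ we may restrict the factor $\theta$ of $g$ to $[y^{1/3},x]$. By partial summation, each factor of $g$ is then an integral of indicator functions of the primes in an interval, against a measure of total variation $O(L)$. So the estimate of Conjecture \ref{EH} holds for $g$ on subintervals of $\I$, with a loss of $e^{O(\ell^4)}$.

For such a subinterval $I'$, the prime number theorem applied to the factor $\theta$ gives $\sum_{n\in I'}g(n)=|I'|+O(xe^{-L^{1/3}})$. Together with \eqref{S1}, this shows that
\begin{equation}\label{flat}
\sum_{q\le x^{1-1/\ell^{15}}}\ \max_{I'\subset\I}\ \max_{(a,q)=1}\Big|\sum_{n\in I',\ n\equiv a\ (q)}g^\flat(n)\Big|\ll xe^{-\ell^{14}}.
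\end{equation}

Put $c_m=g^\flat(P_2(n))$ if $m=P_1(n)$ with $n\in I$, and $c_m=0$ otherwise. We claim that this sequence is balanced. Admissibility gives $(a_i,b_i)=1$. So the condition $d\mid P_1(n)$ is either impossible or places $n$ in one class modulo $d$. In the latter case $P_2(n)$ runs over one class modulo $|a_2|d$.

The $d$ for which this class is reduced are covered by \eqref{flat}. If it is not reduced, some prime $p\mid d$ divides both $P_1(n)$ and $P_2(n)$ on the whole class, and so $p\mid h$. When $p\le w$, the function $g^\flat$ vanishes on the class. At most $L$ primes $p>w$ divide $h$, and their multiples $d$ contribute $\ll xe^{O(\ell^4)}/w$ to \eqref{bal}. This proves the claim.

Let $\simeq$ denote equality up to $O(xe^{-\ell^5/2})$. By \eqref{S3} and \eqref{bal} we have $C(\Lambda^\sharp,g^\flat)\simeq0$. By Lemma \ref{AS} we have $C(f,g^\flat)\simeq(-1)^kC(\theta,g^\flat)$. Therefore
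\[
C(f^\flat,g^\flat)\simeq(-1)^kC(\theta^\flat,g^\flat).
\]
The same statements hold with the two forms exchanged. Hence
\[
C(f,g)-M\simeq C(f^\flat,g^\flat)\simeq(-1)^{k+k'}C(\theta^\flat,\theta^\flat).
\]
Taking $f=g=\theta$ identifies the last sum, and the lemma follows.
\end{proof}

The next two lemmas describe what happens if an admissible pair is rarely prime, in the sense that
\begin{equation}\label{few}
\#\{n:\ P_1(n)\text{ and }P_2(n)\text{ are primes in }\I\}\le xe^{-\ell^5}.
\end{equation}
Call $n$ \emph{exceptional} if $P_1(n)$ and $P_2(n)$ are rough numbers in $\I$ and $\lambda(P_1(n)P_2(n))=1$.

\begin{lemma}\label{par}
Assume Conjecture \ref{EH} and \eqref{few}. There are $O(xe^{-\ell^5/3})$ exceptional integers.
\end{lemma}

\begin{proof}
Let $I$ be the interval on which both forms take values in $\I$. By \eqref{few} and Lemma \ref{corr}, $C(f,g)\ll xe^{-\ell^5/2}$ whenever the orders of $f$ and $g$ have the same parity.

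Let $m=q_0\cdots q_k$ be the prime factorization of a rough number in $\I$. The integers $u_i=\lceil\log q_i\rceil$, $1\le i\le k$, define a weight $f$ of order $k$. Since $\theta_{u_i}(q_i)\gg(\log y)/\sigma=\ell^7$, we have $f(m)\ge1$. There are at most $e^{O(\ell^4)}$ weights with integer parameters. Summing $C(f,g)$ over the pairs of them whose orders have equal parity proves the lemma.
\end{proof}

\begin{lemma}\label{dbl}
Assume GRH, Conjecture \ref{EH} and \eqref{few}. Let $j\le L^6$ be a positive multiple of $6a_1a_2$, and let $t=jh$. Let $I$ be an interval with $|I|\gg x$ and $I,\,I+t\subset\I$. Suppose that the four numbers
\begin{equation}\label{four}
\frac{N-z(N+t)}{a_2j},\quad\frac{(1-z)(N+t)}{a_1j},\quad\frac{N-z(N+t)}{a_2jz},\quad\frac{(1-z)N}{a_1jz}
\end{equation}
lie in $\I$ for all $N\in I$ and $z\in[e^{-4},e^{-1}]$. Then, uniformly in $h$ and $j$,
\[
\sum_{N\in I}\theta(N)\theta(N+t)=(2+o(1))\,\Sg(t)|I|.
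\]
\end{lemma}

\begin{proof}
Put $\kappa=\lceil100\ell\rceil$ and $u=L/(10\kappa)$. Let $f=\theta*\theta_u*\cdots*\theta_u$ have order $2\kappa$, and let $g=\theta*\theta_{\kappa u}$. The orders have opposite parity. By \eqref{S2} and Lemma \ref{corr} for the pair $N,N+t$, it is enough to prove that
\begin{equation}\label{goal}
\sum_{N\in I}f(N)g(N+t)=o(\Sg(t)x).
\end{equation}

Choose primes $q_{i,+},q_{i,-}$ $(1\le i\le\kappa)$ with law $\theta_u(p)/p$, and a prime $b$ with law $\theta_{\kappa u}(p)/p$, all independently. Let $Q=\prod_iq_{i,+}q_{i,-}$. Then $Q$ and $b$ are rough and coprime, and $Qb\le x^{1/3}$. Next choose $N$ uniformly among the integers of $I$ with $Q\mid N$ and $b\mid N+t$.

Let $\mathcal P$ be the event that $N/Q$ and $(N+t)/b$ are both prime. When the convolutions are expanded, an event $\mathcal E$ contributes $O(xL^2\,\PP(\mathcal P\cap\mathcal E))$ to the sum in \eqref{goal}. For given $Q$ and $b$, the two cofactors are linear forms of determinant $t$ in a variable that takes at least $x^{1/2}$ values. So the upper bound sieve \cite[Theorem 2.3]{HR} gives
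\begin{equation}\label{ub}
\PP\big(\mathcal P\mid(q_{i,\pm}),b\big)\ll\Sg(t)L^{-2}.
\end{equation}
For $\varepsilon\in\{\pm\}^\kappa$ put $c_\varepsilon=\prod_iq_{i,\varepsilon_i}$ and $z_\varepsilon=c_\varepsilon/b$.

\medskip
\emph{Step 1: many $z_\varepsilon$ have the right size.} Divide $[u-\Delta,u+\Delta]$ into equal cells of length between $1/(2\kappa)$ and $1/\kappa$. Given $b$ and the cells that contain the numbers $\log q_{i,\pm}$, let $\mathcal C$ be the set of $\varepsilon$ for which $z_\varepsilon\in[e^{-4},e^{-1}]$ for all choices of primes in those cells. We show that
\begin{equation}\label{many}
\PP(|\mathcal C|\ge L^{60})=1-o(1).
\end{equation}

By the prime number theorem we can couple the $q_{i,\pm}$ with independent Gaussians $\xi_{i,\pm}$ of mean $u$ and variance $\sigma^2$, independent of $b$, so that with probability $1-o(1)$ every $\xi_{i,\pm}$ lies in the cell of $\log q_{i,\pm}$. In that case $\varepsilon\in\mathcal C$ as soon as $\log b-\sum_i\xi_{i,\varepsilon_i}\in[2,3]$. Write
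\[
\sum_i\xi_{i,\varepsilon_i}=S+\sigma\sqrt{\kappa/2}\;\eta_\varepsilon,\qquad S=\frac12\sum_i(\xi_{i,+}+\xi_{i,-}).
\]
The $\eta_\varepsilon$ are standard Gaussians, independent of $(S,b)$. The correlation of $\eta_\varepsilon$ and $\eta_{\varepsilon'}$ is $\varrho=\kappa^{-1}\sum_i\varepsilon_i\varepsilon_i'$.

Our condition says that $\eta_\varepsilon$ lies in an interval determined by $S$ and $b$, of length between $1/L$ and $1$. Since $\log b-S=O(\sigma\sqrt\kappa)$ in probability, this interval lies in $[-T,T]$ outside an event whose probability tends to $0$ as $T\to\infty$. Fix $T$ and such an interval, and let $X$ count the $\eta_\varepsilon$ in it. Then $\mathbb EX\gg_T2^\kappa/L\ge L^{68}$.

For $|\varrho|\le1/2$, the joint density of $\eta_\varepsilon,\eta_{\varepsilon'}$ on $[-T,T]^2$ is $1+O_T(|\varrho|)$ times the product of their densities. The mean of $|\varrho|$ over all pairs is at most $\kappa^{-1/2}$. The proportion of pairs with $|\varrho|>1/2$ is at most $2e^{-\kappa/8}$. Hence
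\[
\operatorname{Var}X\ll_T\big(\kappa^{-1/2}+Le^{-\kappa/8}\big)(\mathbb EX)^2,
\]
and \eqref{many} follows from Chebyshev's inequality. By \eqref{ub}, the event $|\mathcal C|<L^{60}$ contributes $o(\Sg(t)x)$ to \eqref{goal}.

\medskip
\emph{Step 2: some $z_\varepsilon$ gives rough values.} Condition on $b$ and on the cells, and suppose that $|\mathcal C|\ge L^{60}$. Define $n=n(N,z)$ by either of the equations
\begin{equation}\label{nz}
P_1(n)=\frac{N-z(N+t)}{a_2j},\qquad P_2(n)=\frac{(1-z)(N+t)}{a_1j}.
\end{equation}
They are equivalent because $a_1P_2-a_2P_1=h=t/j$. Let $\mathcal A$ be the event that $N(N+t)$ is rough. Let $\mathcal B_\varepsilon\subset\mathcal A$ be the event that, in addition, $n=n(N,z_\varepsilon)$ is an integer and $P_1(n)P_2(n)$ is rough.

These events are given by local conditions at the primes $p\le y$. Indeed $z_\varepsilon(N+t)$ is an integer, so the denominator of $n$ divides $a_1a_2j$. We compute the local densities. Fix $N$ with $p\nmid N(N+t)$, and let $z$ be uniform in $\mathbb Z_p^\times$. Let $\varpi_p$ be the probability that $n(N,z)\in\mathbb Z_p$ and $p\nmid P_1(n)P_2(n)$.

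If $p\nmid j$, then $p\ge5$, and the condition is that $z$ avoids $1$ and $N/(N+t)$ modulo $p$. So $\varpi_p=(p-3)/(p-1)$ if $p\nmid t$, and $\varpi_p=(p-2)/(p-1)$ if $p\mid t$.

If $p\mid j$, we use $z=1-a_1jP_2(n)/(N+t)$. This affine map sends $\mathbb Z_p$ into $1+p\mathbb Z_p$ and multiplies Haar measure by $|a_1a_2j|_p$. If $P_1P_2$ has $\nu(p)$ roots modulo $p$, then
\[
\varpi_p=|a_1a_2j|_p\,\frac{p-\nu(p)}{p-1},
\]
which is positive by admissibility. The conditions at the primes $p\mid j$ depend only on $N$ and $z$ modulo $j^3$.

In every case $\varpi_p$ is independent of $N$, and
\[
\varpi:=\prod_{p\le y}\varpi_p\gg j^{-2}L^{-2}\ge L^{-14}.
\]

Now let $r\le j^3e^{u/20}$ have no prime factor above $y$. By GRH and partial summation, each $q_{i,\pm}$, conditioned on its cell, lies in a given reduced class modulo $r$ with probability $1/\varphi(r)+O(e^{-u/3})$. If $\varepsilon\ne\varepsilon'$, each of $c_\varepsilon$ and $c_{\varepsilon'}$ contains a variable that the other does not. Given all the primes, $N$ lies in any class modulo $r$ with probability $1/r+O(x^{-1/2})$. So the law of $(N,z_\varepsilon,z_{\varepsilon'})$ modulo $r$ is within $O(re^{-u/3})$, in total variation, of the uniform law on
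\[
(\mathbb Z/r\mathbb Z)\times(\mathbb Z/r\mathbb Z)^\times\times(\mathbb Z/r\mathbb Z)^\times.
\]

We impose the conditions modulo $j^3$ exactly. We sieve by the other primes up to $y$, using \eqref{FL} with $y^s=e^{u/20}$. Then $s\asymp\ell^2$, and the remainders total $O(e^{-u/5})$. Let $V\gg L^{-2}$ be the product of the local densities of $\mathcal A$. For $\varepsilon\ne\varepsilon'$ we obtain
\begin{align*}
\PP(\mathcal A)&=V\big(1+O(L^{-20})\big),\\
\PP(\mathcal B_\varepsilon)&=V\varpi\big(1+O(L^{-20})\big),\\
\PP(\mathcal B_\varepsilon\cap\mathcal B_{\varepsilon'})&=V\varpi^2\big(1+O(L^{-20})\big).
\end{align*}
By Chebyshev's inequality, the probability given $\mathcal A$ that no $\mathcal B_\varepsilon$ with $\varepsilon\in\mathcal C$ occurs is
\[
\ll L^{-20}+(\varpi|\mathcal C|)^{-1}\ll L^{-20}.
\]
Since $\mathcal P\subset\mathcal A$, this case contributes $O(xL^{-18})$ to \eqref{goal}.

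\medskip
\emph{Step 3: the identity.} Suppose finally that $\mathcal P$ and $\mathcal B_\varepsilon$ both occur, with $\varepsilon\in\mathcal C$. Write $c=c_\varepsilon$, $N=cm$ and $N+t=bm'$, and put
\[
A=\frac{b-c}{a_1j},\qquad B=\frac{m-m'}{a_2j},\qquad n'=n(N,c/b),\qquad n''=n'+jAB.
\]
By \eqref{nz},
\[
P_1(n')=cB,\qquad P_2(n')=Am'.
\]
Both values are rough integers, and $c,m'$ are coprime to $a_1a_2j$. So $A$ and $B$ are rough integers. Thus $n''$ is an integer, and
\[
P_1(n'')=cB+(b-c)B=bB,\qquad P_2(n'')=Am'+A(m-m')=Am.
\]
All four values are rough. They lie in $\I$, being the numbers \eqref{four} with $z=c/b$. Their product is
\[
P_1(n')P_2(n')P_1(n'')P_2(n'')=(AB)^2N(N+t).
\]
On $\mathcal P$ the number $N(N+t)$ has $2\kappa+3$ prime factors, counted with multiplicity. Therefore one of $n'$ and $n''$ is exceptional.

Either of $n',n''$ determines $N$ once we choose the divisors $B$ and $A$ of its two values. A rough number up to $x$ has at most $2^{\ell^3}$ divisors. By Lemma \ref{par}, only $O(4^{\ell^3}xe^{-\ell^5/3})$ integers $N$ can occur in this case. By \eqref{sup} they contribute $o(x)$. This proves \eqref{goal}.
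\end{proof}

\section{Proof of Theorem \ref{T1}}
Here $h$ is fixed. It is enough to show that \eqref{few} fails for all large $x$, so suppose that it holds along a sequence $x\to\infty$.

Put $q=6a_1a_2h$, $H=hL^3$ and $I=(x/4,x/2]$. Let $t=jh$ be a multiple of $q$ with $hL\le t\le H$. The numbers \eqref{four} are positive and of order $x/j$, so they lie in $\I$. Lemma \ref{dbl} therefore applies to every such $t$.

Consider
\[
W=\sum_{\substack{a\bmod q\\(a,q)=1}}\int_{x/4-H}^{x/2}\Big(\sum_{v<n\le v+H,\ n\equiv a\ (q)}\Lambda(n)\Big)^2dv.
\]
Since $H/L^2\to\infty$, the estimate \eqref{G2} gives
\[
W=(1+o(1))\frac{|I|H^2}{\varphi(q)}.
\]
On the other hand, we may expand the square and discard nonnegative terms. By Lemma \ref{dbl} and \eqref{SS},
\[
W\ge2\sum_{\substack{hL\le t\le H\\ q\mid t}}(H-t)\sum_{N\in I}\theta(N)\theta(N+t)=(2+o(1))\frac{|I|H^2}{\varphi(q)}.
\]
This contradiction proves the first assertion.

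Now let $d\ge2$ be even. Choose distinct primes $r_1,\dots,r_{d-1}>d$, and let $a$ be their product. Choose $b>a$ with $b\equiv-i\pmod{r_i}$ for each $i$. The forms $an+b$ and $an+b+d$ are an admissible pair. For $n\ge1$, every integer strictly between their values is a proper multiple of some $r_i$. So whenever both values are prime, they are consecutive primes. This proves the second assertion. \qed

\section{Proof of Theorem \ref{T2}}
Let $h$ be large and even. Put $x=h(\log h)^5$, $P_1(n)=n$ and $P_2(n)=h-n$. This pair is admissible, and $a_1b_2-a_2b_1=h$. Since $\ell^5=(\log\log h)^5+o(1)$, it is again enough to show that \eqref{few} fails.

Suppose that it holds. Put $q=6h$ and $I=(x/2000,x/1000]$, and let $t=jh$ be a multiple of $q$ in $(x/4,x/2]$. Then $j\asymp L^5$. For $N\in I$ and $z\ge e^{-4}$ we have
\[
z(N+t)-N\ge x/220-x/1000.
\]
As $a_2=-1$, the numbers \eqref{four} are positive and of order $x/j$. So Lemma \ref{dbl} applies, and with \eqref{SS} it gives
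\begin{equation}\label{gb}
\sum_{\substack{x/4<t\le x/2\\ q\mid t}}\ \sum_{N\in I}\theta(N)\theta(N+t)=\Big(\frac12+o(1)\Big)\frac{x|I|}{\varphi(q)}.
\end{equation}

Each $N+t$ here lies in $I'=(x/4,\,x/2+x/1000]$. So the left side of \eqref{gb} is at most
\[
\sum_{\substack{a\bmod q\\(a,q)=1}}\Big(\sum_{n\in I,\ n\equiv a\ (q)}\theta(n)\Big)\Big(\sum_{n\in I',\ n\equiv a\ (q)}\theta(n)\Big).
\]
Since $\varphi(q)L^4=o(x)$, the bound \eqref{G1} and Cauchy's inequality show that this equals
\[
(1+o(1))\frac{|I||I'|}{\varphi(q)}=(0.251+o(1))\frac{x|I|}{\varphi(q)}.
\]
This contradicts \eqref{gb} for large $h$. \qed

\section{Proof of Lemma \ref{AS}}
Bombieri \cite{Bo} considered nonnegative sequences with level of distribution $x^{1-\epsilon}$ for every $\epsilon>0$. He showed that the mass of such a sequence on the primes determines, to leading order, its mass on products of any fixed number of primes. Ford \cite{Fo} showed that no fixed level below $1$ suffices.

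Leading order is not enough for us, because the integers $n',n''$ in Lemma \ref{dbl} may lie in a sparse set. To do better, we write $1$ as a combination of $\zeta(s)$ and $\zeta(s+\alpha)$ plus a remainder of small norm, and then raise the remainder to a high power. The Fourier representation of a smooth cutoff used below is the standard one, as in \cite{Po}.

\begin{proof}
Let $k\ge1$ and $u=u_k$. Let $\Gamma$ be the Dirichlet series of $\theta_{u_1}*\cdots*\theta_{u_{k-1}}$. All Dirichlet series are formal, and only their coefficients up to $x$ matter. For $F=\sum F_nn^{-s}$ put
\[
\|F\|=\sum_{n\le x}\frac{|F_n|}n,\qquad\Phi(F)=\sum_{m,n}c_{mn}\Gamma_mF_n.
\]
The norm is submultiplicative, and $\|\Gamma\|\le1$. If $c_{mn}\Gamma_m\ne0$, then
\[
\log n\ge L-7\ell-\sum_{i<k}(u_i+\Delta)\ge u+2\Delta.
\]
Hence, for every $\delta\ge0$,
\begin{equation}\label{rank}
|\Phi(F)|\le xe^{O(\ell^4)}e^{-\delta(u+2\Delta)}\|F(s-\delta)\|.
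\end{equation}

Write $F\approx F'$ if $|\Phi(F-F')|\le x\exp(-\ell^5+O(\ell^4))$. Let $D=-\zeta'/\zeta$ and $D_u=\sum\Lambda(n)K(\log n-u)n^{-s}$. We shall prove that
\begin{equation}\label{step}
DD_u\approx-D.
\end{equation}

This is enough. In the sums of $c_n$ against $f$ and against $\theta*\theta_{u_1}*\cdots*\theta_{u_{k-1}}$, the argument of $\theta$ is at least $e^\Delta$. So \eqref{rank} with $\delta=0$ lets us replace $\theta$ by $\Lambda$. It then lets us replace the series of $\theta_u$ by $D_u$, since their difference has norm $O(e^{-\ell^6/4})$. Thus \eqref{step} removes the factor $\theta_{u_k}$ from $f$ and changes the sign. Repeating this $k\le\ell^3$ times gives the lemma.

\medskip
\emph{Step 1: terms controlled by \eqref{bal}.} Call $T=\sum_{n>Y}\omega(n)n^{-s}$ a \emph{tail} if the supremum and total variation of $\omega$ on $[1,x]$ are at most $L^{O(1)}$. Let $F$ be a sum of $O(\ell^5)$ products, each consisting of $O(\ell^5)$ series with coefficients $O(L)$. We claim that
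\begin{equation}\label{tail}
FT\approx0.
\end{equation}

The coefficients $g_d$ of $\Gamma F$ satisfy $|g_d|\le e^{O(\ell^6)}\tau_\nu(d)$ for some $\nu\ll\ell^5$, where $\tau_\nu$ is the $\nu$-fold divisor function. So $\sum_{d\le x}|g_d|^2/d\le e^{O(\ell^{11})}$. Let $R_d$ be the $d$th term of \eqref{bal}. Trivially $R_d\le xe^{O(\ell^4)}/d$. Partial summation and Cauchy's inequality give
\[
|\Phi(FT)|\le L^{O(1)}\sum_{d\le x/Y}|g_d|R_d\le x\exp\big(O(\ell^{11})-\ell^{14}/2\big),
\]
which proves the claim.

\medskip
\emph{Step 2: a remainder of small norm.} Fix a smooth function $G$ supported on $[-1,2]$ and equal to $1$ on $[0,1]$. Put
\[
Z(s)=\sum_nG\Big(\frac{\log n}{\log Y}\Big)n^{-s},\qquad\beta=\frac1{\ell\log Y}.
\]
Then $\sigma\beta=\ell^3$, $\sigma^2\beta=\Delta$ and $\beta\Delta=\ell^6$. For complex $|\alpha|\le\beta$ define
\[
E_\alpha(s)=\frac{Z(s+\beta)-Z(s)-\frac\beta\alpha\big(Z(s+\alpha)-Z(s)\big)}{\zeta(s+\beta)}.
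\]
Here and below, a value at $\alpha=0$ means the limit. We claim that
\begin{equation}\label{small}
\|E_\alpha(s-\delta)\|\ll1/\ell\qquad(|\alpha|\le\beta,\ 0\le\delta\le\beta/2).
\end{equation}

Put $v=\log n/\log Y$. The coefficient of $n^{-s}$ in the numerator of $E_\alpha(s-\delta)$ is
\[
G(v)\,e^{\delta v\log Y}\sum_{i\ge2}\frac{(-v\log Y)^i}{i!}\big(\beta^i-\beta\alpha^{i-1}\big).
\]
This has the form $\ell^{-2}G_1(v)e^{-v}$, where $G_1$ is supported on $[-1,2]$ and each of its derivatives is bounded uniformly in $x,\alpha,\delta$. By Fourier inversion,
\[
E_\alpha(s-\delta)=\frac1{\ell^2}\int_{\mathbb R}\widehat G_1(\xi)\,\frac{\zeta(s+\gamma)}{\zeta(s+\beta')}\,d\xi,\qquad\gamma=\frac{1+i\xi}{\log Y},\quad\beta'=\beta-\delta,
\]
with $\widehat G_1(\xi)\ll(2+|\xi|)^{-4}$. The Euler product gives
\[
\Big\|\frac{\zeta(s+\gamma)}{\zeta(s+\beta')}\Big\|\le\exp\Big(\sum_p\frac{|p^{-\gamma}-p^{-\beta'}|}{p-1}\Big).
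\]
For $p\le Y$ we have $|p^{-\gamma}-p^{-\beta'}|\le\min\big(2,(2+|\xi|)\log p/\log Y\big)$. By Mertens' estimates, these primes contribute at most $2\log(2+|\xi|)+O(1)$ to the sum. For $p>Y$ we use the bound $p^{-1/\log Y}+p^{-\beta/2}$, and these primes contribute at most $\log\ell+O(1)$. So the norm is $O((2+|\xi|)^2\ell)$, and \eqref{small} follows.

\medskip
\emph{Step 3: partial fractions.} Put $J=\lceil\ell^5\rceil$ and
\[
B_\alpha=\zeta(s)+\frac\beta\alpha\big(\zeta(s+\alpha)-\zeta(s)\big),\qquad Q_\alpha=\frac1{\zeta(s+\beta)}\sum_{i=0}^{J-1}E_\alpha^i.
\]
We have $\zeta(s+\beta)(1-E_\alpha)=B_\alpha+T_\alpha$, where the $n$th coefficient of $T_\alpha$ is
\[
\big(1-G(v)\big)\Big(n^{-\beta}-1-\frac\beta\alpha(n^{-\alpha}-1)\Big).
\]
So $T_\alpha$ is a tail, uniformly for purely imaginary $\alpha$ with $|\alpha|\le\beta$. Summing the geometric series gives
\begin{equation}\label{bez}
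1=Q_\alpha B_\alpha+Q_\alpha T_\alpha+E_\alpha^J.
\end{equation}
By \eqref{small}, $\|E_\alpha^J\|\le e^{-\ell^5}$, and $\|Q_\alpha(s-\delta)\|\ll L$ throughout the range of \eqref{small}.

Let $\alpha$ be purely imaginary. The series $\zeta'-Z'$ and its shift by $\alpha$ are tails. So \eqref{tail} gives
\[
D(s)D(s+\alpha)\approx\frac{Z'(s)Z'(s+\alpha)}{\zeta(s)\zeta(s+\alpha)}.
\]
Multiply the right side by \eqref{bez}. The second and third terms are negligible, by \eqref{tail} and \eqref{rank} respectively. This leaves
\begin{equation}\label{pf}
D(s)D(s+\alpha)\approx\frac{U_\alpha+V_\alpha}\alpha,
\end{equation}
where
\[
U_\alpha=\beta Q_\alpha\frac{Z'(s)Z'(s+\alpha)}{\zeta(s)},\qquad V_\alpha=(\alpha-\beta)Q_\alpha\frac{Z'(s)Z'(s+\alpha)}{\zeta(s+\alpha)}.
\]

The coefficients of $U_\alpha$ and $V_\alpha$ are holomorphic in $\alpha$, and $U_0+V_0=0$. The series $Z'$ is supported on $n\le Y^2$, and $Y^\beta\ll1$. So for complex $|\alpha|\le\beta$ we have
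\begin{equation}\label{UV}
\|U_\alpha\|\le L^{O(1)},\qquad\|V_\alpha(s-\delta)\|\le L^{O(1)}\ \text{ if }\ \delta=\operatorname{Re}\alpha\in[0,\beta/2].
\end{equation}

\medskip
\emph{Step 4: the residue.} Fourier inversion for the Gaussian gives
\[
DD_u=\frac1{2\pi i}\int_{-i\infty}^{i\infty}D(s)D(s+\alpha)\,e^{\alpha u+\sigma^2\alpha^2/2}\,d\alpha.
\]
The part with $|\alpha|>\beta/2$ has norm at most $L^{O(1)}e^{-\ell^6/8}$. On the rest we apply \eqref{pf}.

Let $\mathcal L_\pm$ be the polygonal path through
\[
-i\beta/2,\qquad \pm\beta/4-i\beta/2,\qquad \pm\beta/4+i\beta/2,\qquad i\beta/2.
\]
The function $(U_\alpha+V_\alpha)/\alpha$ is holomorphic, so we may move the integral to $\mathcal L_+$. We then move the term containing $U_\alpha$ to $\mathcal L_-$, passing a pole at $\alpha=0$. Thus
\[
DD_u\approx U_0+\frac1{2\pi i}\int_{\mathcal L_-}U_\alpha e^{\alpha u+\sigma^2\alpha^2/2}\frac{d\alpha}\alpha+\frac1{2\pi i}\int_{\mathcal L_+}V_\alpha e^{\alpha u+\sigma^2\alpha^2/2}\frac{d\alpha}\alpha.
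\]
On $\mathcal L_\pm$ write $\alpha=\pm\delta+i\tau$. Apply $\Phi$, and use \eqref{rank} and \eqref{UV}, with no shift on $\mathcal L_-$ and with the shift $\delta$ on $\mathcal L_+$. Since $u\ge2\Delta$, both integrands are at most
\[
xe^{O(\ell^4)}\exp\big(-2\delta\Delta+\sigma^2(\delta^2-\tau^2)/2\big).
\]
Here $\sigma^2\delta^2/2\le\delta\Delta/8$, and at each point of the paths either $\delta=\beta/4$ or $|\tau|=\beta/2$. So the last exponential is at most $e^{-\ell^6/8}$, and $DD_u\approx U_0$.

Finally, $B_0=\zeta+\beta\zeta'$. Multiply \eqref{bez} at $\alpha=0$ by $Z'/\zeta$, and use \eqref{tail} and \eqref{rank} as before. We obtain
\[
-D\approx\frac{Z'}\zeta\approx Q_0Z'+\beta Q_0\frac{Z'\zeta'}\zeta\approx Q_0Z'+U_0.
\]
By \eqref{rank} with $\delta=\beta/2$, we have $Q_0Z'\approx0$. Hence $U_0\approx-D$. This proves \eqref{step} and the lemma.
\end{proof}

\end{document}
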